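# Convergence of the Etingof–Kazhdan quantization and non-formal biquantization of Lie bialgebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We prove that the Etingof–Kazhdan quantization of an arbitrary finite-dimensional complex Lie bialgebra $\mathfrak g$, built from the Knizhnik–Zamolodchikov associator, converges on every finite-dimensional module over the double of $\mathfrak g$. The twist and the $R$-matrix are meromorphic functions of $h\in\mathbf C$, with poles only at explicit values that generalize roots of unity. It follows that quantization is an analytic isomorphism from the classical $r$-matrices near $0$ onto the quantum $R$-matrices near $1$, that every $\mathfrak g$ is quantized by finitely generated Hopf algebras with a numerical parameter, and that $\mathfrak g$ has a biquantization in which both variables may take complex values.*

## Introduction

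Quantum groups come in two forms. In the formal one [Dri87], the deformation parameter $h$ is an indeterminate. In the non-formal one, introduced by Jimbo [Jim85] for simple Lie algebras, the parameter is a complex number and the quantum group is an ordinary Hopf algebra. Answering questions of Drinfeld [Dri92], Etingof and Kazhdan [EK96], [EK98] showed that every Lie bialgebra and every classical $r$-matrix has a formal quantization.

Kassel and Turaev [KT00] refined this theorem to a biquantization over $\mathbf C[u][[v]]$. The model for their construction, the skein bialgebra of a surface [Tur91], is polynomial in both variables. In the algebraic construction only $u$ can be given a value, because the Etingof–Kazhdan series are not known to converge.

Non-formal quantizations have so far been obtained in special cases. For simple Lie algebras there are explicit formulas, which cover all Belavin–Drinfeld structures [ESS00]. The standard one is related to the Knizhnik–Zamolodchikov (KZ) equations at a numerical parameter by [KL94]. At the other extreme, Etingof and Gelaki [EG01, Theorem 5.5], [EG08] observed that the universal series terminate under nilpotency assumptions.

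This paper treats all finite-dimensional complex Lie bialgebras. Our main result is that the Etingof–Kazhdan twist $J$, its inverse, and the $R$-matrix converge on every finite-dimensional module $X$ over the double. No change of gauge is needed. The three series extend meromorphically to the whole plane. Their poles have the form $2\pi i/\ell$, where $\ell$ is a rational combination of eigenvalues of the classical $r$-matrix on $X\otimes X$.

We draw three consequences. First, $r\mapsto R(r)$ is an exponential map for the Yang–Baxter equation: every solution of the quantum equation close to $1$ comes from a unique small solution of the classical one. Secondly, the algebraic groups generated by $\mathfrak g$, by its dual and by its double are quantized by finitely generated Hopf algebras over a ring of meromorphic functions. Thirdly, the biquantization square and the duality of [KT00] exist with numerical $u$ and $v$.

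The difficulty is that $J$ is a matrix element of a product of associators whose arguments are differential operators on an infinite-dimensional space. We compute this matrix element in a finite-dimensional subquotient. To find the subquotient, we prove that every classical $r$-matrix degenerates, under a one-parameter group of conjugations, to a standard $r$-matrix of a reductive group. The computation of $J$ then takes place on a finite infinitesimal neighbourhood of a Borel subgroup. The descent through parabolic subalgebras used for the degeneration is inspired by the classifications in [BD82] and [Del01].

The paper is organized as follows. Section 1 recalls the twist, and Section 2 states the results (Theorems 2.2, 2.4, 2.6 and 2.8). Section 3 constructs the degeneration. Section 4 expresses $J$ through differential operators on $GL(X)\times GL(X)$. Section 5 treats standard $r$-matrices. The four theorems are proved in Sections 6–8. The appendix gives examples and shows that the poles cannot be avoided.

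The ground field is $\mathbf C$, and all Lie algebras are finite-dimensional. A *semi-invariant* is a vector spanning a stable line.

## 1. The Etingof–Kazhdan twist

**1.1. Doubles and $r$-matrices.** Let $\mathfrak g=\mathfrak g_+$ be a Lie bialgebra and $\mathfrak d=\mathfrak g_+\oplus\mathfrak g_-$ its double, with invariant form $\langle\,,\rangle$. Choose dual bases $(x_j)$ of $\mathfrak g_+$ and $(y_j)$ of $\mathfrak g_-$, and put
$$r=\sum_j x_j\otimes y_j,\qquad t=r+r_{21}.$$
The tensor $r$ is *quasitriangular*. This means that $t$ is invariant and that $r$ satisfies the classical Yang–Baxter equation (CYBE)
$$[r_{12},r_{13}]+[r_{12},r_{23}]+[r_{13},r_{23}]=0 .$$

A quasitriangular tensor $r$ on a Lie algebra $\mathfrak a$ defines the cobracket $\delta(x)=[x\otimes1+1\otimes x,r]$. We use three standard facts ([RS88], [EK96, Section 5], [EK98, Lemma 1.7]).

(a) The maps $r'(\xi)=(\xi\otimes\mathrm{id})r$ and $r''(\xi)=-(\mathrm{id}\otimes\xi)r$ are Lie algebra morphisms $\mathfrak a^*\to\mathfrak a$, and $r'-r''$ is contraction with $t$. The *left support* $\mathfrak a_+=\operatorname{Im}r''$ is a Lie subbialgebra. Its dual is isomorphic, as a Lie algebra, to the *right support* $\mathfrak a_-=\operatorname{Im}r'$.

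(b) If a subalgebra $\mathfrak b$ contains $\mathfrak a_-$, there are a double $\mathfrak d$ with $\mathfrak g_-=\mathfrak b$ and a morphism $\mathfrak d\to\mathfrak a$ that is the identity on $\mathfrak b$ and sends the canonical tensor to $r$.

(c) If $\dim X<\infty$, every solution of the CYBE in $\operatorname{End}(X)^{\otimes2}$ is the image of the canonical tensor under a representation of some double on $X$.

**1.2. The associator.** Let $\Phi(a,b)=G_1^{-1}G_0$ be the KZ associator [Dri90]. Here $G_0\sim z^{a/2\pi i}$ at $0$ and $G_1\sim(1-z)^{b/2\pi i}$ at $1$ are solutions of
$$2\pi i\,G'=\Bigl(\frac az+\frac b{z-1}\Bigr)G.$$
The logarithm of $\Phi$ is a Lie series without linear terms. Hence $\Phi(a,b)=1$ if $a$ and $b$ commute, and $\Phi(a+c,b)=\Phi(a,b)$ if $c$ commutes with $a$ and $b$.

The *Drinfeld category* consists of the $\mathfrak d$-modules, with morphisms extended to $\mathbf C[[h]]$. Its associativity constraint is $\Phi(ht_{12},ht_{23})$, and its braiding is $c=\mathrm{flip}\circ e^{ht/2}$. We put $\gamma_{V,W}=c_{W,V}^{-1}$.

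**1.3. Lemma.—** *Let $a,b$ be endomorphisms of a finite-dimensional space. The series $\Phi(ha,hb)^{\pm1}$ converge near $0$ and extend meromorphically to $\mathbf C$. At a pole we have $h\ell\in2\pi i\mathbf Z\setminus\{0\}$, where $\ell$ is a difference of two eigenvalues of $a$ or of two eigenvalues of $b$.*

*Proof.—* This is the method of Frobenius. Write $G_0=(\sum p_nz^n)z^{ha/2\pi i}$ with $p_0=1$. Then
$$(2\pi i\,n-h\operatorname{ad}a)\,p_n=-hb\,(p_0+\dots+p_{n-1}).$$
For bounded $h$ and large $n$, the operator on the left has an inverse of norm $O(1/n)$. After clearing finitely many denominators, the $p_n$ therefore grow polynomially in $n$, uniformly in $h$. So $G_0(1/2)$ is meromorphic, with poles as stated. Its determinant is an exponential, by Liouville's formula. The same applies to $G_1(1/2)$. $\square$

**1.4. The twist.** Let $M_\pm=U(\mathfrak d)/U(\mathfrak d)\mathfrak g_\pm$, with generator $1_\pm$, and let $A=M_+^*$. Tensor products with full duals are completed, so that $A\otimes V=\operatorname{Hom}(M_+,V)$. The product $m$ dual to $1_+\mapsto1_+\otimes1_+$ makes $A$ a commutative algebra in the Drinfeld category. For $p\in A\otimes V$ and $q\in A\otimes W$ put
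$$p\cdot q=(m\otimes\mathrm{id}\otimes\mathrm{id})(\mathrm{id}\otimes\gamma_{V,A}\otimes\mathrm{id})(p\otimes q),\tag{1.1}$$
with associativity constraints understood. This product is associative up to the constraints.

Let $F(V)=(A\otimes V)^{\mathfrak g_-}[[h]]$. The evaluation $\mathrm{ev}$ at $1_+$ identifies $F(V)$ with $V[[h]]$. The product (1.1) thus gives an operator $J_{V,W}$ on $(V\otimes W)[[h]]$. Number the factors of $A\otimes V\otimes A\otimes W$ from 1 to 4. Then, as in [EK98, (1.5)],
$$J_{V,W}(p\otimes q)=(\mathrm{ev}\otimes\mathrm{id}\otimes\mathrm{ev}\otimes\mathrm{id})\,\Phi_{1,3,24}^{-1}\,\Phi_{3,2,4}\,e^{-ht_{23}/2}\,\Phi_{2,3,4}^{-1}\,\Phi_{1,2,34}\,(p\otimes q).\tag{1.2}$$

By [EK96, Part II], $(F,J)$ is a tensor functor. The operators $J_{V,W}$ come from an element $J=1+hr/2+\cdots$ of $U(\mathfrak d)^{\otimes2}[[h]]$. The formulas
$$\Delta_h=J^{-1}\Delta J,\qquad R=J_{21}^{-1}e^{ht/2}J=1+hr+\cdots$$
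make $U_h(\mathfrak d)=U(\mathfrak d)[[h]]$ a quasitriangular Hopf algebra quantizing $\mathfrak d$.

This is the functorial construction of Etingof and Kazhdan. The paper [KT00] starts from the variant in Part I of [EK96], which we do not use.

A character $\psi$ of $\mathfrak g_-$ defines an element $x_\psi=\sum\psi(y_j)x_j$. It normalizes $\mathfrak g_-$, since $\langle[x_\psi,y],y'\rangle=\psi([y,y'])=0$ for $y,y'\in\mathfrak g_-$. If $n,n'$ are $\mathfrak g_-$-semi-invariants of weights $\psi,\psi'$, then
$$t(n\otimes n')=x_{\psi'}n\otimes n'+n\otimes x_\psi n'.\tag{1.3}$$

**1.5. Lemma.—** *The associator fixes $n_1\otimes n_2\otimes n_3$ if two of these vectors are $\mathfrak g_-$-invariant and the remaining one is semi-invariant. The same holds for $\mathfrak g_+$.*

*Proof.—* Fix the semi-invariant, of weight $\psi$, and let the other two vectors range over all invariants. On the span of these tensors, (1.3) shows that each of $t_{12}$, $t_{23}$ acts by zero or by $x_\psi$ on one invariant factor. These operators commute. $\square$

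## 2. Statement of the main results

**2.1. Non-resonant parameters.** Let $X$ be a finite-dimensional $\mathfrak d$-module. Let $\Lambda\subset\mathbf C$ be the $\mathbf Q$-span of the eigenvalues of $r$ on $X\otimes X$, and put
$$\Omega=\mathbf C\setminus\{2\pi i/\ell\;:\;\ell\in\Lambda,\ \ell\ne0\}.$$
The complement of $\Omega$ is countable. A number $h\neq0$ lies in $\Omega$ exactly when no $e^{h\ell}$ with $\ell\in\Lambda\setminus\{0\}$ is a root of unity.

Let $\mathcal K\subset\mathbf C[[h]]$ be the ring of meromorphic functions on $\mathbf C$ with no pole in $\Omega$. It is a localization of the ring of entire functions, hence a Bézout domain. So torsion-free $\mathcal K$-modules are flat, and they are free if finitely generated.

**2.2. Theorem.—** *For every Lie bialgebra $\mathfrak g$ and every finite-dimensional $\mathfrak d$-module $X$, the operators $J$, $J^{-1}$ and $R$ on $X\otimes X$ have entries in $\mathcal K$. In other words, these series converge near $h=0$ and extend to meromorphic functions on $\mathbf C$ with no pole in $\Omega$.*

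**2.3. The Yang–Baxter varieties.** Fix a finite-dimensional vector space $X$. Let $Z$ and $Y$ be the sets of solutions in $\operatorname{End}(X)^{\otimes2}$ of the CYBE and of $R_{12}R_{13}R_{23}=R_{23}R_{13}R_{12}$, respectively. By 1.1 (c), each $r\in Z$ has a quantization $\sum h^nR_n(r)$. The coefficient $R_n$ is a homogeneous polynomial of degree $n$ in $r$ (see Section 4).

**2.4. Theorem.—** *The series $R(r)=\sum R_n(r)$ converges uniformly near $0$ in $Z$. It defines an isomorphism of reduced complex spaces from a neighbourhood of $0$ in $Z$ onto a neighbourhood of $1$ in $Y$.*

Theorems 2.2 and 2.4 are proved in Section 6.

**2.5. Algebraic groups.** Let $D$, $G_+$, $G_-$ be the smallest algebraic subgroups of $GL(X)$ whose Lie algebras contain the images of $\mathfrak d$, $\mathfrak g_+$, $\mathfrak g_-$. For the rest of this section we take $X$ faithful, which is possible by Ado's theorem. Then $\mathcal O(D)$ is a subspace of $U(\mathfrak d)^*$ that separates the elements of $U(\mathfrak d)$.

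**2.6. Theorem.—** *(a) The submodule $\mathcal O_h(D)=\mathcal O(D)\otimes\mathcal K$ of the dual of $U_h(\mathfrak d)$ is a finitely generated coquasitriangular Hopf algebra over $\mathcal K$. For $h\in\Omega$, the finite-dimensional comodules over its fibre at $h$ form a braided category equivalent to $\operatorname{Rep}(D)$ with the KZ constraints evaluated at $h$.*

*(b) There are flat Hopf quotients $\mathcal O_h(G_\pm)$ of $\mathcal O_h(D)$ whose reductions modulo $h$ are the Poisson Hopf algebras $\mathcal O(G_\pm)$. The $R$-matrix induces a nondegenerate pairing between them.*

Theorem 2.6 is proved in Section 7.

**2.7. Biquantization.** We recall the corners of the biquantization square of [KT00, Section 2]. Let $U^n(\mathfrak g)$ be the standard filtration of $U(\mathfrak g)$. The co-Poisson bialgebra $V_u(\mathfrak g)$ is $\bigoplus_nU^n(\mathfrak g)u^n\subset U(\mathfrak g)[u]$, with cobracket $ux\mapsto u^2\delta(x)$. The bialgebra $E_v(\mathfrak g)$ is $S(\mathfrak g)[[v]]$, with coproduct dual to the group law $v^{-1}\log(e^{vy}e^{vy'})$ on $\mathfrak g^*$. The first reduces to $S(\mathfrak g)$ modulo $u$, and the second modulo $v$.

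We replace the ground ring $\mathbf C[u][[v]]$ by its subring
$$\mathcal S=\mathcal K[u,v]/(uv-h).$$
Its elements can be evaluated at every $(u,v)\in\mathbf C^2$ with $uv\in\Omega$.

**2.8. Theorem.—** *For every Lie bialgebra $\mathfrak g$ there is a flat Hopf algebra $\mathcal A$ over $\mathcal S$ with the following properties.*

*(a) $\mathcal A/v\mathcal A=V_u(\mathfrak g)$ as co-Poisson bialgebras, and $\mathcal A/(u,v)=S(\mathfrak g)$ as bi-Poisson bialgebras. The bialgebra $\mathcal A/u\mathcal A$ is commutative, and its $v$-adic completion is $E_v(\mathfrak g)$.*

*(b) $\mathcal A[v^{-1}]=\mathcal O_h(G_-)^{\mathrm{op}}[v^{\pm1}]$, so this algebra is finitely generated. If $\mathfrak g_-=\operatorname{Lie}G_-$, then $\mathcal A$ itself is finitely generated.*

*(c) There are a Hopf algebra $\mathcal A'$ with the corresponding properties for $\mathfrak g^*$, with $u$ and $v$ exchanged, and a nondegenerate bialgebra pairing $\mathcal A\times\mathcal A'\to\mathcal S$.*

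The coproduct of $\mathcal A$ takes values in the algebraic tensor product. The $v$-adic completion of $\mathcal A$ is a biquantization in the sense of [KT00, Definition 1.4]. Theorem 2.8 is proved in Section 8.

## 3. Degeneration of a classical $r$-matrix

**3.1. Standard $r$-matrices.** Let $M$ be a connected reductive group with Lie algebra $\mathfrak m$. We call a quasitriangular tensor $r_0\in\mathfrak m\otimes\mathfrak m$ *standard* if, for some maximal torus $H$ and some system of positive roots,
$$r_0\in(\mathfrak h\otimes\mathfrak h)\oplus\bigoplus_{\alpha>0}\mathfrak m_\alpha\otimes\mathfrak m_{-\alpha}.$$
Its symmetric part may be degenerate. We regard its component $r_{\mathfrak h}\in\mathfrak h\otimes\mathfrak h$ as a bilinear form on the characters of $H$, and put $t_{\mathfrak h}=r_{\mathfrak h}+(r_{\mathfrak h})_{21}$. The half-sum of the positive roots is denoted by $\varrho$.

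**3.2. Proposition.—** *Let $X$ be a finite-dimensional $\mathfrak d$-module, and write $r$ also for the image of $r$ in $\operatorname{End}(X)^{\otimes2}$. There are a Levi subgroup $M$ of $D$, a standard $r_0\in\mathfrak m\otimes\mathfrak m$, and a cocharacter $\lambda$ of $GL(X)$ such that*
$$r=r_0+r_1+r_2+\cdots,\qquad r_k\text{ of weight }k\text{ under conjugation by }\lambda.$$
*Moreover, $\lambda$ normalizes every Borel subgroup of $M$ containing $H$.*

We first prove two lemmas.

**3.3. Lemma.—** *If a Lie bialgebra $\mathfrak a$ and its dual are both semisimple, then $\mathfrak a=0$.*

*Proof.—* Take a nonzero example of least dimension. By Whitehead's lemma, $\delta$ is the coboundary of some $w\in\Lambda^2\mathfrak a$. The left side of the CYBE for $w$ is invariant, so it is a combination of the Cartan trivectors of the simple factors. Adding to $w$ suitable multiples of their Casimir tensors gives a quasitriangular $r\neq0$ that defines $\delta$.

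The supports $\mathfrak a_\pm$ are quotients of $\mathfrak a^*$, hence semisimple. By 1.1 (a) and minimality, $r'$ and $r''$ are isomorphisms. Put $\theta=r''r'^{-1}\in\operatorname{Aut}(\mathfrak a)$. The image $\mathfrak i$ of $1-\theta$ is the image of $t$, so it is an ideal. The automorphism $\theta$ preserves $\mathfrak i$ and the complementary ideal, and is therefore the identity on the latter. So $1-\theta$ is bijective on $\mathfrak i$. An automorphism of a nonzero semisimple Lie algebra has the eigenvalue $1$ [BM55]. Hence $\mathfrak i=0$ and $t=0$.

Now $r^{-1}$ is a nondegenerate 2-cocycle on $\mathfrak a$. It has the form $\mathrm{Killing}(z,[\,\cdot\,,\cdot\,])$ with $z\ne0$. But $z$ lies in the kernel of this form, a contradiction. $\square$

**3.4. Lemma.—** *Let $M$ be connected reductive and $r\in\mathfrak m\otimes\mathfrak m$ quasitriangular. There is a cocharacter $\lambda$ of $M$ such that $r$ is the sum of a standard $r_0$ and of terms of positive weight. It takes values in the torus $H$ of $r_0$.*

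*Proof.—* We use induction on $\dim M$. The case of a torus is trivial.

Suppose that the left support $\mathfrak m_+$ lies in a proper parabolic subalgebra $\bigoplus_{a\ge0}\mathfrak m(a)$, where the grading comes from a cocharacter $\lambda_1$. Write $r=\sum r_{a,b}$ accordingly. We have $r_{a,b}=0$ for $a<0$. For $b<0$ it follows that
$$r_{a,b}=t_{a,b}-(r_{b,a})_{21}=t_{a,b},$$
which vanishes unless $a+b=0$. Hence
$$r=r_{0,0}+\sum_{a>0}t_{a,-a}+(\text{terms of positive }\lambda_1\text{-weight}).$$
The component of the CYBE of degree $(0,0,0)$ shows that $r_{0,0}$ is quasitriangular on $\mathfrak m(0)$. Apply the induction hypothesis to $r_{0,0}$ and the centralizer of $\lambda_1$. This gives a torus $H$, positive roots of $\mathfrak m(0)$, and a cocharacter $\lambda_2$. Declare the roots of the $\mathfrak m(a)$, $a>0$, to be positive as well. The tensor $\sum_{a>0}t_{a,-a}$ is $H$-invariant, so it lies in $\bigoplus_{\alpha>0}\mathfrak m_\alpha\otimes\mathfrak m_{-\alpha}$. Thus $\lambda=n\lambda_1+\lambda_2$ works for large $n$.

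If $\mathfrak m_-$ lies in a proper parabolic subalgebra, apply the same argument to $r_{21}$ and reverse the positive roots.

Suppose finally that neither support lies in a proper parabolic subalgebra. Let $\mathfrak z$ be the centre of $\mathfrak m$. The algebraic hull of the image of $\mathfrak m_\pm$ in the adjoint group has trivial unipotent radical, by [BT71]. Its connected centre is also trivial, because the centralizer of a nontrivial torus lies in a proper parabolic subgroup. So the images of $\mathfrak m_\pm$ in $\mathfrak m/\mathfrak z$ are semisimple.

Since $\delta(\mathfrak z)=0$, the annihilator $\mathfrak z^\perp$ contains $[\mathfrak m^*,\mathfrak m^*]$. Hence $r''(\mathfrak z^\perp)\supset[\mathfrak m_+,\mathfrak m_+]$ and $r'(\mathfrak z^\perp)\supset[\mathfrak m_-,\mathfrak m_-]$. The supports of the image of $r$ in $(\mathfrak m/\mathfrak z)^{\otimes2}$ are therefore exactly the images of $\mathfrak m_\pm$. They vanish, by 1.1 (a) and Lemma 3.3. So $\mathfrak m_+\subset\mathfrak z$ lies in every parabolic subalgebra, and $M$ is a torus. $\square$

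**3.5. Proof of Proposition 3.2.—** Write $\operatorname{Lie}D=\mathfrak m\oplus\mathfrak n$, where $\mathfrak n$ is the Lie algebra of the unipotent radical. Split the filtration $(\mathfrak n^kX)_k$ by $M$-submodules, and let $\lambda_0$ act with weight $k$ on the $k$-th summand. Then $\lambda_0$ centralizes $M$, and $\mathfrak n$ lies in the sum of the positive weight spaces of $\operatorname{End}(X)$. So $r$ is the sum of its projection to $\mathfrak m\otimes\mathfrak m$ and of terms of positive weight. This projection is quasitriangular. If $\lambda'$ is the cocharacter that Lemma 3.4 gives for it, take $\lambda=n\lambda_0+\lambda'$ with $n$ large. $\square$

**3.6. Corollary.—** *The space $\Lambda$ is the $\mathbf Q$-span of the values of $r_{\mathfrak h}$ on characters of $H$. It contains the eigenvalues of $r$ on $V\otimes V$ for every $V\in\operatorname{Rep}(D)$.*

*Proof.—* Let $W$ be a finite-dimensional rational $GL(X)$-module. As $r_0$ is a limit of conjugates of $r$, the two tensors have the same eigenvalues on $W\otimes W$. Those of $r_0$ are the numbers $r_{\mathfrak h}(\mu,\nu)$, where $\mu,\nu$ are weights of $W$. The weights of $X$ generate the character group of $H$, and every $V$ is a subquotient of some $W$. $\square$

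## 4. The twist in terms of differential operators

Let $\mathcal E$ be the space of regular maps $f(g_1,g_3)$ from $GL(X)\times GL(X)$ to $X\otimes X$. The two tensor factors are numbered 2 and 4. For $y\in\operatorname{End}(X)$, let $\partial^{(i)}_y$ be the derivative along $g_i\mapsto g_ie^{sy}$. To any tensor $r=\sum x_j\otimes y_j\in\operatorname{End}(X)^{\otimes2}$ we attach the operators
$$\tau_{ik}(r)=\tau_{ki}(r)=-\sum_j\,(g_ix_jg_i^{-1})^{(k)}\,\partial_{y_j}^{(i)}\quad(i=1,3;\ k=2,4),\qquad\tau_{24}(r)=r+r_{21}.$$
They are linear in $r$. They are also equivariant for $GL(X)$, acting by conjugation on $r,g_1,g_3$ and naturally on $X\otimes X$. Define
$$\eta(w\otimes w')=g_1w\otimes g_3w',\qquad\mathrm{ev}(f)=f(1,1).$$

**4.1. Lemma.—** *If $r$ comes from a $\mathfrak d$-module structure on $X$, then $J_{X,X}=\mathrm{ev}\circ\Psi\circ\eta$, where*
$$\begin{aligned}\Psi={}&\Phi\bigl(-h(\tau_{12}+\tau_{14}+\tau_{23}+\tau_{34}),\,h(\tau_{23}+\tau_{34})\bigr)^{-1}\,\Phi(h\tau_{23},h\tau_{24})\\&\times e^{-h\tau_{23}/2}\,\Phi(h\tau_{23},h\tau_{34})^{-1}\,\Phi\bigl(h\tau_{12},h(\tau_{23}+\tau_{24})\bigr).\end{aligned}$$

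*Proof.—* Identify $A$ with the functions on the formal group $\exp\mathfrak g_-$ by $\varphi(g)=\varphi(g1_+)$. For $\xi\in\mathfrak d$ we have
$$\xi g1_+=g(\operatorname{Ad}_g^{-1}\xi)1_+=\sum_j\langle\xi,\operatorname{Ad}_gx_j\rangle\,gy_j1_+ .$$
Hence
$$(\xi\varphi)(g)=-\sum_j\langle\xi,\operatorname{Ad}_gx_j\rangle\,(\partial_{y_j}\varphi)(g).\tag{4.1}$$
Since $t$ is inverse to the invariant form, it acts on $A\otimes X$ as $-\sum_j(\operatorname{Ad}_gx_j)\,\partial_{y_j}$. Therefore the pull-back map $\mathcal E\to A\otimes X\otimes A\otimes X$ intertwines each $\tau_{ik}$ with $t_{ik}$. The invariant in $A\otimes X$ with value $w$ at $1_+$ is the function $g\mapsto gw$.

It remains to remove $t_{13}$ from (1.2). It occurs only in $\Phi_{1,3,24}=\Phi(ht_{13},h(t_{23}+t_{34}))$. The operator $t_{13}+t_{12}+t_{14}+t_{23}+t_{34}$ commutes with both arguments, so it may be subtracted from $t_{13}$. $\square$

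In particular, $J_{X,X}$ depends only on the image of $r$. Its coefficient of $h^n$ is a $GL(X)$-equivariant homogeneous polynomial of degree $n$ in that image.

## 5. Standard $r$-matrices

In this section $r_0\in\mathfrak m\otimes\mathfrak m$ is standard, and $\Lambda$ is the $\mathbf Q$-span of the values of $r_{\mathfrak h}$. Let $B\supset H$ be the Borel subgroup of the negative roots. Its Lie algebra $\mathfrak b$ contains the right support of $r_0$. So 1.1 (b) gives a double $\mathfrak d_0$ with $\mathfrak g_-=\mathfrak b$, and a morphism $\pi:\mathfrak d_0\to\mathfrak m$.

The adjoint action of $\mathfrak b$ on $\mathfrak d_0$ integrates to a rational action of $B$. By (4.1), $A_0=\mathcal O(B)$ is a $\mathfrak d_0$-submodule of $A$, on which $B$ acts by left translations. We call a $\mathfrak d_0$-module *basic* if it is a tensor product of copies of $A_0$ and of finite-dimensional $M$-modules. For disjoint sets $P,Q$ of tensor factors, put $t_{PQ}=\sum_{i\in P,\,k\in Q}t_{ik}$.

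We let $H$ act on $A_0$ by conjugation and on $M$-modules by restriction. We call the resulting action on a basic module the *adjoint action*.

**5.1. Lemma.—** *On a basic module, the algebra generated by the $t_{ik}$ acts locally finitely, and all eigenvalues of the operators $t_{PQ}$ lie in $\Lambda$.*

*Proof.—* Suppose there are $n$ copies of $A_0$. The canonical tensor of $\mathfrak d_0$ is $H$-invariant, so by (4.1) right translations by $H$ on $A_0$ commute with $\mathfrak d_0$. Together with the diagonal action of $H\subset B$, they give an action of $H^{n+1}$ that commutes with all $t_{ik}$ and all Casimir operators.

The weight spaces of $H^{n+1}$ are finite-dimensional. Indeed, write $B=N_-H$. The $n$ right weights determine the component in $\mathcal O(H)^{\otimes n}$, and $\mathcal O(N_-)^{\otimes n}$ has finite-dimensional $H$-weight spaces. This proves local finiteness.

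Let $\chi$ be a character of $B$. Then $\pi(x_\chi)=r_{\mathfrak h}(\,\cdot\,,\chi)\in\mathfrak h$. For $g\in B$, the element $\operatorname{Ad}_g^{-1}x_\chi-x_\chi$ lies in $\mathfrak b$, so it equals its image under $\pi$. By (4.1), $x_\chi$ acts on $A_0$ as the infinitesimal conjugation by $\pi(x_\chi)$. Thus
$$x_\chi\text{ acts on every basic module by the adjoint action of }r_{\mathfrak h}(\,\cdot\,,\chi).\tag{5.1}$$
In particular, its eigenvalues lie in $\Lambda$.

The Casimir element of $\mathfrak d_0$ is $C=2\sum x_jy_j+\kappa$, where $\kappa=\sum[y_j,x_j]$. For $y\in\mathfrak b$ we have $\langle\kappa,y\rangle=\operatorname{tr}_{\mathfrak b}\operatorname{ad}y=-2\varrho(y)$. Invariance of $r_0+(r_0)_{21}$ gives $\pi(\kappa)=-t_{\mathfrak h}(2\varrho,\cdot\,)$. Hence $\kappa=x_{-2\varrho}-r_{\mathfrak h}(2\varrho,\cdot\,)$. On a $B$-semi-invariant of weight $\chi$, the element $C$ therefore acts as
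$$x_{2\chi-2\varrho}-r_{\mathfrak h}(2\varrho,\chi).$$
Every nonzero eigenspace of $C$ is a rational $B$-module, so it contains a semi-invariant. Thus the eigenvalues of $C$ on basic modules lie in $\Lambda$. Finally, $2t_{PQ}=C_{P\cup Q}-C_P-C_Q$, and these three operators commute. $\square$

Let $\mathcal C$ be the category of subquotients of basic modules. By Lemmas 1.3 and 5.1, the associator and the braiding on $\mathcal C$ can be evaluated at any $h\in\Omega$. The identities of the formal theory persist by analytic continuation. So $\mathcal C$ is a braided category, $A_0$ is a commutative algebra in it, and (1.1) computes the value of $J$ at $h$.

**5.2. Lemma.—** *For $h\in\Omega$ and finite-dimensional $M$-modules $V,W$, the value of $J_{V,W}$ at $h$ is invertible.*

*Proof.—* We first enlarge $M$. Replace it by $M\times H$, with the second factor acting trivially on $V$ and $W$, and replace $r_{\mathfrak h}$ by the form
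$$\bigl((\mu,\chi),(\nu,\psi)\bigr)\mapsto r_{\mathfrak h}(\mu+\chi,\nu)-r_{\mathfrak h}(\psi,\mu+\chi).$$
The added tensor lies in the Cartan subalgebra and its symmetric part is central. So the new $r_0$ is again standard. The space $\Lambda$ is unchanged, and so is $J_{V,W}$, by Lemma 4.1. The new form depends on $(\mu,\chi)$ only through $\mu+\chi$. Hence every character of $\mathfrak g_+$ that occurs in a composition series of $V$ now extends to a one-dimensional $M$-module.

By (1.3) and (5.1), the operators $t_{12}$ and $t_{23}$ commute on products of three $B$-semi-invariants. So the associator is trivial on such products, and multiplication of semi-invariants is strictly associative. The semi-invariants of $A_0$ are the multiples of the characters $\omega$ of $B$. Multiplication by $\omega$ is therefore injective on the semi-invariants of any left or right $A_0$-module in $\mathcal C$, with inverse given by $\omega^{-1}$.

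For a right $A_0$-module $N$ in $\mathcal C$, consider the product map
$$J_N:N^B\otimes(A_0\otimes W)^B\longrightarrow(N\otimes W)^B .$$
For $N=A_0\otimes V$ this is $J_{V,W}$, up to an associativity constraint. So it suffices to prove that $J_N$ is injective. Since $J_N$ is natural in $N$ and taking invariants is left exact, we may pass to the quotients of a finite filtration of $N$ by $A_0$-submodules.

Grade all basic modules through the adjoint action of a regular dominant cocharacter that separates the weights of $V$. Then $A_0$ has degrees $\ge0$, and $V_{\ge k}$ is stable under $\mathfrak g_+$. Put
$$N_k=\{f\in A_0\otimes V:\ g^{-1}f(g)\in V_{\ge k}\text{ for all }g\in B\}.$$
Evaluation at $1$ is $\mathfrak g_+$-linear, and $U(\mathfrak d_0)=U(\mathfrak g_+)U(\mathfrak b)$. Hence $N_k$ is the largest $\mathfrak d_0$-submodule that evaluates into $V_{\ge k}$. Its degrees are $\ge k$, so it is also the largest graded submodule with degrees $\ge k$. The action of $A_0$ is $\mathfrak d_0$-linear and preserves degrees. It follows that $N_k$ is an $A_0$-submodule.

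As a $\mathfrak d_0$-module, $Q=N_k/N_{k+1}$ is coinduced from the $\mathfrak g_+$-module $V_{\ge k}/V_{\geq k+1}$, with regular functions on $B$ as coefficients. By the first paragraph, $Q\cong A_0\otimes E$ as a $\mathfrak d_0$-module, where $E$ is a sum of copies of a single one-dimensional module. In particular, $Q$ contains $E=1\otimes E$, and $\dim Q^B=\dim E$.

The action map $\iota:E\otimes A_0\to Q$ is $B$-linear. It is injective on the semi-invariants $e\otimes\omega$, so it is injective. Choose $\omega$ so that $E\otimes\omega$ is invariant. Comparing dimensions gives $Q^B=E\cdot\omega$. For $e\in E$ and $q\in(A_0\otimes W)^B$ we have
$$(e\cdot\omega)\cdot q=e\cdot(\omega\cdot q)=(\iota\otimes\mathrm{id})\,\Phi^{-1}\bigl(e\otimes(\omega\cdot q)\bigr).$$
Both $\iota$ and $q\mapsto\omega\cdot q$ are injective. Hence $J_Q$ is injective. $\square$

## 6. Proofs of Theorems 2.2 and 2.4

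Take $M$, $r_0$ and $\lambda$ as in Proposition 3.2, and $B$ as in Section 5. By Corollary 3.6, the two definitions of $\Lambda$ agree.

**6.1. Proposition.—** *The module $\mathcal E$ over the operators $\tau_{ik}(r)$ has a finite-dimensional subquotient through which $\eta$ and $\mathrm{ev}$ factor. On this subquotient, the combinations of the $\tau_{ik}(r)$ that occur as arguments in $\Psi$ have all their eigenvalues in $\Lambda$.*

*Proof.—* Let $I$ be the ideal of $B\times B$ in $\mathcal O(GL(X)\times GL(X))$. For $n\le0$, let $I^n$ be the whole ring. The operators $\tau_{ik}(r_0)$ differentiate only along $\mathfrak b$, so they preserve each $I^n\mathcal E$. On
$$\mathcal E/I\mathcal E=A_0\otimes X\otimes A_0\otimes X$$
they are the operators $t_{ik}$ of $\mathfrak d_0$.

The quotient $I^n/I^{n+1}$ is an $\mathcal O(B\times B)$-module that is equivariant for right translations. By the fundamental theorem on Hopf modules, it has a basis of invariant elements. Hence $I^n\mathcal E/I^{n+1}\mathcal E$ is a direct sum of copies of $\mathcal E/I\mathcal E$, as a module over the $\tau_{ik}(r_0)$. For a finitely generated algebra, an extension of locally finite modules is locally finite. By Lemma 5.1, the $\tau_{ik}(r_0)$ act locally finitely on every $\mathcal E/I^n\mathcal E$. The arguments in $\Psi$ correspond to operators $\pm t_{PQ}$, so their eigenvalues there lie in $\Lambda$.

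Now grade $\mathcal E$ by $\lambda$. The ideal $I$ is graded, since $\lambda$ normalizes $B$. The maps $\eta$ and $\mathrm{ev}$ have degree $0$. Let the degrees of $X\otimes X$ lie in $[a,b]$, and put
$$\mathcal N=\bigoplus_{n\ge a}\,(I^{\,b+1-n}\mathcal E)_n\ \subset\ \mathcal E_{\ge a}.$$
The operators $\tau_{ik}(r_0)$ preserve $\mathcal N$. For $l\ge1$, the operator $\tau_{ik}(r_l)$ raises the degree by $l$. It lowers the power of $I$ by at most one, because it has order at most one. So it preserves $\mathcal N$ too. Moreover $\mathrm{ev}$ kills $\mathcal N$: it kills $I\mathcal E$, and it kills $\mathcal E_n$ for $n>b$.

The quotient
$$\mathcal E_{\ge a}/\mathcal N=\bigoplus_{n=a}^b\,(\mathcal E/I^{\,b+1-n}\mathcal E)_n$$
has a finite filtration by degree, and $\tau_{ik}(r)$ acts on its successive quotients as $\tau_{ik}(r_0)$. It is therefore locally finite, with eigenvalues as required. The submodule generated by $\eta(X\otimes X)$ is the desired subquotient. $\square$

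**6.2. Proof of Theorem 2.2.—** Compute $\mathrm{ev}\circ\Psi\circ\eta$ in the subquotient of Proposition 6.1. Lemmas 4.1 and 1.3 show that $J_{X,X}$ has entries in $\mathcal K$.

Each Taylor coefficient of $\det J_{X,X}$ is a conjugation-invariant polynomial in $r$. So this determinant is the same for $r$ and for $r_0$. By Lemma 5.2 it has no zero in $\Omega$. Hence $J^{-1}$ and $R=J_{21}^{-1}e^{ht/2}J$ have entries in $\mathcal K$. $\square$

**6.3. Proof of Theorem 2.4.—** We first make the convergence uniform, by an argument of Hartogs type. Let $f_n$ be a fixed matrix entry of $R_n$. By Theorem 2.2, $\sup_n|f_n(r)|^{1/n}<\infty$ for each $r\in Z$.

Let $Z'$ be an irreducible component of the cone $Z$, and $p:Z'\to\mathbf C^d$ a finite surjective linear projection, of degree $e$. The characteristic polynomial of $f_n$ over $\mathbf C^d$ has polynomial coefficients $\sigma_{k,n}$, homogeneous of degree $kn$, for $1\le k\le e$. On a dense open set independent of $n$, they are the elementary symmetric functions of the values of $f_n$ on the fibres of $p$. By Baire's theorem, $|\sigma_{k,n}|\le C^n$ on some ball, for some $C$ and all $n\geq1$. By Bernstein's growth inequality for polynomials, the same holds on the unit ball with a larger $C$. The roots of these polynomials then satisfy a similar bound, so $|f_n|\le C_1^n$ near $0$ in $Z'$. By homogeneity, $\sum R_n$ converges uniformly near $0$ in $Z$. Its sum is a holomorphic map to $Y$.

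Now give $Z$ and $Y$ the scheme structures defined by their equations. Universality of the quantization [EK98, Theorem 1.2 (iii) and Section 1.4] means that the Yang–Baxter equation for $R(r)$ follows formally from the CYBE for $r$. It thus holds over any commutative algebra of coefficients, and we obtain a morphism of completed local rings $\widehat{\mathcal O}_{Y,1}\to\widehat{\mathcal O}_{Z,0}$.

We conclude as in [EE05]. The lowest-order part of the Yang–Baxter equation at $1$ is the CYBE. This gives a surjection $\mathcal O(Z)\to\operatorname{gr}\widehat{\mathcal O}_{Y,1}$. Since $R(r)=1+r+\cdots$, its composite with
$$\operatorname{gr}\widehat{\mathcal O}_{Y,1}\longrightarrow\operatorname{gr}\widehat{\mathcal O}_{Z,0}=\mathcal O(Z)$$
is the identity. So the morphism of completed local rings is an isomorphism, and it remains one after reduction. A holomorphic map that induces an isomorphism of completed local rings is a local isomorphism. $\square$

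## 7. Proof of Theorem 2.6

**7.1. Proof of Part (a).—** Apply Theorem 2.2 to $V\oplus W$ and use Corollary 3.6. We see that $J^{\pm1}$ and $R^{\pm1}$ have entries in $\mathcal K$ on $V\otimes W$, for all $V,W\in\operatorname{Rep}(D)$. By the twist equation, so does the associator on triple products.

Since $\Delta_h=J^{-1}\Delta J$, products of matrix coefficients of $V$ and $W$ span the same $\mathcal K$-module as the matrix coefficients of $V\otimes W$. Thus $\mathcal O_h(D)$ is a coquasitriangular bialgebra, generated by the coefficients of $X$ and $X^*$. Modulo $h$ it is $\mathcal O(D)$, with the Poisson bracket dual to $\delta$. Its coalgebra is undeformed, and the value of $J$ at $h\in\Omega$ gives the stated equivalence.

It remains to show that $\mathcal O_h(D)$ is stable under the antipode. Let $z_V$ be the composite
$$V\to(V\otimes V^*)\otimes V\xrightarrow{\ \Phi\ }V\otimes(V^*\otimes V)\to V,$$
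formed with the usual pairing and copairing. It is natural in $V$ and has entries in $\mathcal K$. If $V$ is simple, it is a module over the reductive quotient $M$ of $D$, and $z_V^{-1}\dim V$ is its quantum dimension in the Drinfeld category. Drinfeld's equivalence with the Drinfeld–Jimbo algebra ([Dri89], [Dri90], [Kas95, Chapters XIX–XX]), applied to each simple factor of $\mathfrak m$, gives
$$z_V^{-1}\dim V=\sum_\mu(\dim V_\mu)\,e^{h\,t_{\mathfrak h}(\varrho,\mu)}.\tag{7.1}$$
This is an entire function. Using a composition series, we see that $z_V$ is invertible over $\mathcal K$ for every $V$.

The tensor functor $F$ therefore gives a $U_h(\mathfrak d)$-invariant pairing between $F(V^*)$ and $F(V)$ whose matrix is invertible over $\mathcal K$. Its inverse is the copairing corrected by $z_V^{-1}$ and $J^{-1}$. So the antipode maps the $\mathcal K$-span of the coefficients of $V$ onto that of the coefficients of $V^*$. $\square$

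For Part (b) we need to know that semi-invariants survive quantization.

**7.2. Lemma.—** *Let $V$ be any $\mathfrak d$-module.*

*(a) If $s\in V$ is $\mathfrak g_-$-semi-invariant, there is $s_h\in V[[h]]$, congruent to $s$ modulo $h$, such that $R(W\otimes s_h)\subset W[[h]]\otimes s_h$ for all finite-dimensional $W$.*

*(b) If $\xi\in V^*$ is $\mathfrak g_+$-semi-invariant, then $(\xi\otimes\mathrm{id})R_{V,W}\in\xi\otimes\operatorname{End}(W)[[h]]$ for all finite-dimensional $W$.*

*Proof.—* By the definition of $R$, the equality $R(p\otimes q)=\sum p'\otimes q'$ means that
$$(\mathrm{id}\otimes c)(p\cdot q)=\sum q'\cdot p'.\tag{7.2}$$

(a) Let $\psi$ be the weight of $s$, and $\omega\in A$ the semi-invariant of weight $\psi$ with $\omega(1_+)=1$. For any module $U$, left and right multiplication by $\omega$ are bijections from $F(U)$ onto the semi-invariants of weight $\psi$ in $(A\otimes U)[[h]]$, because they are so modulo $h$. Define $s_h\in F(V)$ by $s_h\cdot\omega=1\otimes s$.

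Let $q\in F(W)$. By (1.3), $c_{A\otimes W,V}(q\otimes s)=s\otimes q'$, where $q'=e^{hx_\psi/2}q\in F(W)$. By the hexagon axiom, this reads
$$(\mathrm{id}\otimes c_{W,V})\bigl(q\cdot(1\otimes s)\bigr)=(1\otimes s)\cdot q'.$$
Write $\omega\cdot q'=q''\cdot\omega$ with $q''\in F(W)$. By Lemma 1.5, the two sides are $\bigl((\mathrm{id}\otimes c)(q\cdot s_h)\bigr)\cdot\omega$ and $(s_h\cdot q'')\cdot\omega$. Cancelling $\omega$ gives $R(q\otimes s_h)=q''\otimes s_h$.

(b) Let $M_\xi=U(\mathfrak d)\otimes_{U(\mathfrak g_+)}\mathbf C\xi$ and $L=M_\xi^*$. The natural map $M_\xi\to V^*$ gives a morphism $j:V\to L$. Let $m_L:A\otimes L\to L$ be dual to the morphism $\xi\mapsto1_+\otimes\xi$. By the proof of Lemma 1.5 for $\mathfrak g_+$, it makes $L$ an $A$-module in the Drinfeld category. So $\hat\jmath=m_L(\mathrm{id}\otimes j):A\otimes V\to L$ is $A$-linear. The space $L^{\mathfrak g_-}$ is spanned by a vector $l$ with $l(\xi)=1$. For $p\in F(V)=V[[h]]$ we have $\hat\jmath(p)=\xi(p)\,l$.

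Let $q\in F(W)$. Commutativity of $A$ and naturality of $\gamma$ give
$$(\hat\jmath\otimes\mathrm{id})(p\cdot q)=(m_L\gamma_{L,A}\otimes\mathrm{id})\bigl(\hat\jmath(p)\otimes q\bigr)=\xi(p)\,\alpha(q),$$
$$(\hat\jmath\otimes\mathrm{id})(\mathrm{id}\otimes\gamma_{W,V})(q\cdot p)=(m_L\otimes\mathrm{id})(\mathrm{id}\otimes\gamma_{W,L})\bigl(q\otimes\hat\jmath(p)\bigr)=\xi(p)\,\beta(q).$$
Here $\alpha$ and $\beta$ are maps $F(W)\to(L\otimes W)^{\mathfrak g_-}[[h]]\cong W[[h]]$ that do not depend on $p$. Both are the identity modulo $h$. Apply $(\hat\jmath\otimes\mathrm{id})(\mathrm{id}\otimes\gamma_{W,V})$ to (7.2). We obtain $(\xi\otimes\mathrm{id})R=\xi\otimes\beta^{-1}\alpha$. $\square$

**7.3. Proof of Part (b).—** As in [Rad93] and [KT00], define maps $\rho_\pm:\mathcal O_h(D)\to U_h(\mathfrak d)$ by
$$\rho_+(b)=(\mathrm{id}\otimes b)R,\qquad\rho_-(b)=(b\otimes\mathrm{id})R.$$
The first reverses products and preserves coproducts. The second preserves products and reverses coproducts. Let $P_\pm$ be their images, and put $\mathcal O_h(G_\pm)=\mathcal O_h(D)/\operatorname{Ker}\rho_\mp$. These $\mathcal K$-modules are torsion-free, hence flat. The form $(b\otimes b')R$ pairs them nondegenerately, since $\mathcal O(D)$ separates the elements of $U(\mathfrak d)$.

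Elements of $P_\pm$ act on all $D$-modules by matrices over $\mathcal K$. Therefore
$$\text{elements of }P_\pm\text{ that are independent over }\mathcal K\text{ remain independent over }\mathbf C[[h]].\tag{7.3}$$
So $P_\pm\otimes_{\mathcal K}P_\pm$ embeds in $U(\mathfrak d)^{\otimes2}[[h]]$. Together with $(S\otimes S)R=R$, where $S$ is the antipode, this shows that the kernels of $\rho_\pm$ are Hopf ideals.

We must identify their reductions modulo $h$. We write $\bar b\in\mathcal O(D)$ for the reduction of $b$. Let $\delta^k=(\mathrm{id}-\varepsilon)^{\otimes k}\Delta_h^{(k)}$ be Drinfeld's maps, where $\Delta_h^{(k)}$ is the iterated coproduct with $k$ factors. As in [KT00, proof of Lemma 7.4],
$$\begin{aligned}\delta^k\rho_+(b)&=(\mathrm{id}^{\otimes k}\otimes b)\bigl((R_{1,k+1}-1)\cdots(R_{k,k+1}-1)\bigr)\\&=h^k\sum\bar b(y_{j_1}\cdots y_{j_k})\,x_{j_1}\otimes\dots\otimes x_{j_k}+O(h^{k+1}).\end{aligned}\tag{7.4}$$
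If $\rho_+(b)=0$, then $\bar b$ vanishes on $U(\mathfrak g_-)$, and hence on $G_-$.

Conversely, by Chevalley's theorem $G_-$ is the stabilizer of a line $\mathbf Cs$ in some $V\in\operatorname{Rep}(D)$. Stabilizers are reduced in characteristic zero. So the ideal of $G_-$ is generated by the functions $g\mapsto\zeta(gs)$, where $\zeta\in V^*$ and $\zeta(s)=0$. Lift $\zeta$ to a form $\zeta_h$ that vanishes on $s_h$. By Lemma 7.2 (a), the coefficient $a\mapsto\zeta_h(as_h)$ is killed by the extension of $\rho_+$ to $\mathbf C[[h]]$. By (7.3), it is a $\mathbf C[[h]]$-combination of elements of $\operatorname{Ker}\rho_+$. Thus the reduction of $\operatorname{Ker}\rho_+$ is the whole ideal of $G_-$.

The argument for $G_+$ is the same, using a line in $V^*$ and Lemma 7.2 (b). $\square$

## 8. Proof of Theorem 2.8

As in [KT00], we put $h=uv$ and separate the two variables in $R$. We do this with a Rees construction, in the spirit of [Gav07]. Write $P=P_+$, and put
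$$P^n=P\cap h^nU(\mathfrak d)[[h]]\quad(n\ge0),\qquad P^n=P\quad(n<0),$$
$$\mathcal A=\bigoplus_{n\in\mathbf Z}P^nv^{-n}\ \subset\ P[v^{\pm1}].$$
This is an $\mathcal S$-algebra, with $u=hv^{-1}$. For $a\in P^n$, let $a_n\in U(\mathfrak d)$ be the coefficient of $h^n$ in $a$. The rule $av^{-n}\mapsto a_nu^n$ embeds the algebra $\mathcal A/v\mathcal A=\bigoplus P^n/P^{n+1}$ in $U(\mathfrak d)[u]$.

**8.1. Lemma.—** *The image of this embedding is $V_u(\mathfrak g)$.*

*Proof.—* Let $a\in P^n$. By (7.4), $\delta^{n+1}(a)$ is divisible by $h^{n+1}$. So $a_n$ is killed by the undeformed map $\delta^{n+1}$, whose kernel is $U^n(\mathfrak d)$ by [KT00, (3.11)].

Next apply Lemma 7.2 (b) to $V=A$ and $\xi=\mathrm{ev}$. It shows that $\mathrm{ev}\circ a'$ is a multiple of $\mathrm{ev}$ for every $a'\in P$. Since $\Delta_h(a)\in P\otimes P$, we get $(\mathrm{ev}\otimes\mathrm{id})\Delta_h(a)\in\mathrm{ev}\otimes U(\mathfrak d)[[h]]$. The coefficient of $h^n$ gives, in Sweedler's notation for $U(\mathfrak d)$,
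$$\sum S(a_{n(1)})1_+\otimes a_{n(2)}\in1_+\otimes U(\mathfrak d).$$
By the Poincaré–Birkhoff–Witt theorem, this means $a_n\in U(\mathfrak g_+)$. So $a_n\in U^n(\mathfrak g_+)$.

Conversely, if $b(1)=0$, then $\rho_+(b)=h\sum\bar b(y_j)x_j+\cdots$. As $X$ is faithful, the image contains $ux$ for all $x\in\mathfrak g_+$. These elements generate $V_u(\mathfrak g)$. $\square$

**8.2. The Hopf structure.** The module $\mathcal A$ has no $v$-torsion, $\mathcal A/v\mathcal A$ is free over $\mathcal S/(v)=\mathbf C[u]$, and $\mathcal A[v^{-1}]=P[v^{\pm1}]$ is flat over $\mathcal S[v^{-1}]=\mathcal K[v^{\pm1}]$. These three facts imply that $\mathcal A$ is flat over $\mathcal S$.

It follows that $\mathcal A\otimes_{\mathcal S}\mathcal A$ embeds in $(P\otimes P)[v^{\pm1}]$. Its component at $v^{-n}$ is $\sum_iP^i\otimes P^{n-i}$. Its reduction modulo $v$ is $V_u(\mathfrak g)\otimes V_u(\mathfrak g)$, which embeds in $U(\mathfrak d)^{\otimes2}[u]$ by taking leading coefficients. By induction on $n$, an element of $P\otimes P$ that is divisible by $h^n$ in $U(\mathfrak d)^{\otimes2}[[h]]$ therefore lies in $\sum_iP^i\otimes P^{n-i}$. So $\Delta_h$ maps $\mathcal A$ to $\mathcal A\otimes_{\mathcal S}\mathcal A$. The counit and the antipode preserve divisibility by $h^n$. Thus $\mathcal A$ is a Hopf algebra.

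If $a=hx+\cdots$ lies in $P^1$, with $x\in\mathfrak g$, then $(\Delta_h-\Delta_h^{\mathrm{op}})(a)=h^2\delta(x)+O(h^3)$. The induced cobracket on $\mathcal A/v\mathcal A$ therefore sends $ux$ to $u^2\delta(x)$. This proves the assertions of (a) about $\mathcal A/v\mathcal A$ and $\mathcal A/(u,v)$.

**8.3. Reduction modulo $u$.** Since $P^n\cap hP=hP^{n-1}$, we have
$$\mathcal A/u\mathcal A=\bigoplus_n\bar P^nv^{-n},$$
where $\bar P^n$ is the image of $P^n$ in $P/hP=\mathcal O(G_-)$. This algebra is commutative.

We claim that $\bar P^n$ consists of the functions that vanish on $U^{n-1}(\mathfrak g_-)$. One inclusion follows from (7.4). For the other, suppose that the class of $a\in P^k$ vanishes on $U^{n-1}(\mathfrak g_-)$, where $0\le k<n$. By (7.4), the undeformed map $\delta^k$ kills $a_k$. So $a_k\in U^{k-1}(\mathfrak g)$, with the convention $U^{-1}=0$. By Lemma 8.1, subtracting an element of $hP^{k-1}$ moves $a$ into $P^{k+1}$ without changing its class. Repeating this step proves the claim.

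The rule $fv^{-n}\mapsto v^{-n}f(e^{vy})$, for $y\in\mathfrak g_-$, now defines a bialgebra morphism $\mathcal A/u\mathcal A\to E_v(\mathfrak g)$. Modulo $v$, it is the sum of the isomorphisms $\bar P^n/\bar P^{n+1}\cong S^n(\mathfrak g)$. Neither side has $v$-torsion, so it becomes an isomorphism after completion. This finishes the proof of (a).

**8.4. Finite generation.** The first assertion of (b) holds because $P\cong\mathcal O_h(G_-)^{\mathrm{op}}$. Suppose that $\mathfrak g_-=\operatorname{Lie}G_-$. By 8.3, $\bar P^n$ is then the $n$-th power of the augmentation ideal of $\mathcal O(G_-)$. So $P^n=(P^1)^n+hP^{n-1}$. Since $h\in P^1$, induction gives $P^n=(P^1)^n$. If finitely many elements $a^{(i)}$ generate $P$, the elements $v^{-1}(a^{(i)}-\varepsilon(a^{(i)}))$ therefore generate $\mathcal A$ over $\mathcal S$.

**8.5. Duality.** Apply the same construction to $P_-$, with $u$ and $v$ exchanged. In the proof of Lemma 8.1, use Lemma 7.2 (a) with $V=M_-$ and $s=1_-$. Let $\mathcal A'$ be the resulting Hopf algebra with the opposite coproduct. Since $\mathfrak g_-^{\mathrm{cop}}=\mathfrak g^*$, it satisfies (a) and (b) for $\mathfrak g^*$.

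For $a=\rho_+(b)\in P_+^n$ and $a'=\rho_-(b')\in P_-^k$, put
$$(av^{-n},\,a'u^{-k})=v^{-n}u^{-k}\,(b'\otimes b)R .$$
The function $(b'\otimes b)R=b'(a)=b(a')$ lies in $\mathcal K$ and is divisible by $h^{\max(n,k,0)}$. So the pairing takes values in $\mathcal S$. It is a bialgebra pairing by the multiplicative properties of $\rho_\pm$, and it is nondegenerate by Theorem 2.6 (b). This proves (c). $\square$

## Appendix. Three examples

**A.1. Commuting supports.** Suppose that all $x_j$ and $y_j$ commute on $X$. The operators $\tau_{ik}$ then commute on the submodule of $A\otimes X\otimes A\otimes X$ generated by the image of $\eta$, so the associators in Lemma 4.1 are trivial. We obtain $J=e^{hr/2}$ and $R=e^{hr}$.

**A.2. Nilpotent $r$-matrices.** Suppose that $r$ is nilpotent as an operator on $X\otimes X$. Then $\Lambda=0$ and $\Omega=\mathbf C$. Corollary 3.6 gives $r_{\mathfrak h}=0$, and invariance of the symmetric part then forces $r_0=0$. The coefficient of $h^n$ in $J$ has $\lambda$-weight at least $n$, so it vanishes for large $n$. Hence $J$ and $R$ are polynomials in $h$. This extends the termination statement of [EG01, Theorem 5.5] to the twist (1.2) of any nilpotent solution of the CYBE.

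**A.3. Poles do occur.** Take the standard tensor $r=E\otimes F+\frac14H\otimes H$ of $\mathfrak{sl}_2$. For every nontrivial module we have $\Lambda=\mathbf Q$, so Theorem 2.2 excludes the values $h\in2\pi i\mathbf Q\setminus\{0\}$. For the simple module of dimension $n$, formula (7.1) gives
$$z_V=\frac{n\sinh(h/2)}{\sinh(nh/2)}.$$
Every $h\in2\pi i(\mathbf Q\setminus\mathbf Z)$ is a pole of this function for some $n$, and hence a pole of the associator. By the twist equation, it is a pole of $J$ or $J^{-1}$ on some pair of modules. The same holds for any meromorphic twist of the KZ associator, so these poles cannot be removed by a change of gauge.

## References

[BD82] A. A. Belavin, V. G. Drinfeld, *Solutions of the classical Yang–Baxter equation for simple Lie algebras*, Funct. Anal. Appl. 16 (1982), 159–180.

[BM55] A. Borel, G. D. Mostow, *On semi-simple automorphisms of Lie algebras*, Ann. of Math. 61 (1955), 389–405.

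[BT71] A. Borel, J. Tits, *Éléments unipotents et sous-groupes paraboliques de groupes réductifs I*, Invent. Math. 12 (1971), 95–104.

[Del01] P. Delorme, *Classification des triples de Manin pour les algèbres de Lie réductives complexes*, J. Algebra 246 (2001), 97–174.

[Dri87] V. G. Drinfeld, *Quantum groups*, Proc. I.C.M. Berkeley 1986, Amer. Math. Soc. (1987), 798–820.

[Dri89] V. G. Drinfeld, *Quasi-Hopf algebras*, Algebra i Analiz 1:6 (1989), 114–148.

[Dri90] V. G. Drinfeld, *On quasitriangular quasi-Hopf algebras and a group closely connected with* $\mathrm{Gal}(\bar{\mathbf Q}/\mathbf Q)$, Algebra i Analiz 2:4 (1990), 149–181.

[Dri92] V. G. Drinfeld, *On some unsolved problems in quantum group theory*, Lecture Notes in Math. 1510, Springer (1992), 1–8.

[EE05] B. Enriquez, P. Etingof, *On the invertibility of quantization functors*, J. Algebra 289 (2005), 321–345.

[EG01] P. Etingof, S. Gelaki, *On cotriangular Hopf algebras*, Amer. J. Math. 123 (2001), 699–713; arXiv:math/0002128.

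[EG08] P. Etingof, S. Gelaki, *Quasisymmetric and unipotent tensor categories*, Math. Res. Lett. 15 (2008), 857–866.

[EK96] P. Etingof, D. Kazhdan, *Quantization of Lie bialgebras, I*, Selecta Math. (N.S.) 2 (1996), 1–41; arXiv:q-alg/9506005.

[EK98] P. Etingof, D. Kazhdan, *Quantization of Lie bialgebras, II*, Selecta Math. (N.S.) 4 (1998), 213–231; arXiv:q-alg/9701038.

[ESS00] P. Etingof, T. Schedler, O. Schiffmann, *Explicit quantization of dynamical r-matrices for finite dimensional semisimple Lie algebras*, J. Amer. Math. Soc. 13 (2000), 595–609.

[Gav07] F. Gavarini, *The global quantum duality principle*, J. reine angew. Math. 612 (2007), 17–33.

[Jim85] M. Jimbo, *A q-difference analogue of $U(\mathfrak g)$ and the Yang–Baxter equation*, Lett. Math. Phys. 10 (1985), 63–69.

[Kas95] C. Kassel, *Quantum groups*, Graduate Texts in Math. 155, Springer, 1995.

[KL94] D. Kazhdan, G. Lusztig, *Tensor structures arising from affine Lie algebras III, IV*, J. Amer. Math. Soc. 7 (1994), 335–381, 383–453.

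[KT00] C. Kassel, V. Turaev, *Biquantization of Lie bialgebras*, Pacific J. Math. 195 (2000), 297–369. Numbering refers to the preprint of 30 September 1998.

[Rad93] D. E. Radford, *Minimal quasitriangular Hopf algebras*, J. Algebra 157 (1993), 285–315.

[RS88] N. Yu. Reshetikhin, M. A. Semenov-Tian-Shansky, *Quantum R-matrices and factorization problems*, J. Geom. Phys. 5 (1988), 533–550.

[Tur91] V. G. Turaev, *Skein quantization of Poisson algebras of loops on surfaces*, Ann. Sci. École Norm. Sup. (4) 24 (1991), 635–704.
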